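\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\im}{\mathrm i}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Alg}{\mathfrak A}
\newcommand{\Aloc}{\mathfrak A_{\mathrm{loc}}}
\newcommand{\Ban}{\mathfrak B}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{KMS States in the Quantization of Infinitely Many Spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We quantize an infinite lattice of classical spins, with the inverse spin $1/S$ as deformation parameter and an arbitrary polynomial interaction of finite range. For all inverse temperatures $\beta\le cS$ we prove that the KMS states are in affine bijection with the Gibbs measures of an explicit, exponentially decaying classical interaction. This interaction differs from the classical limit by $O(\beta(1+\beta)/S)$. For large $S$ the result covers every fixed temperature, including critical points and ordered phases. It identifies the center of the GNS von Neumann algebra with the classical tail algebra and relates KMS states to the formal KMS functionals of deformation quantization. As an application we prove the breaking of discrete symmetries for large quantum spins without reflection positivity.
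\end{abstract}

\tableofcontents

\section{Introduction}

Deformation quantization \cite{BFFLS} views a quantum system as a deformation of a classical one, and thermal equilibrium enters this picture through the KMS condition \cite{BFLS,BRW}. On a connected symplectic manifold the outcome is rigid. A Hamiltonian and a temperature determine one KMS functional up to normalization. Waldmann \cite{Wal} showed that the resulting GNS representations are all unitarily equivalent and that their Tomita-Takesaki theory is a matter of algebra. He attributed this simplicity to the finite number of degrees of freedom, asked for a theory of infinite systems, and proposed to compare formal objects with their convergent counterparts. An infinite system may have many equilibrium states at one temperature. The central question is then what quantization does to this set, that is, to the phase diagram.

In this article we answer the question for spins on the lattice $\ZZ^d$. The phase space is an infinite product of spheres and the deformation parameter is $\lambda=1/S$. The interaction is any polynomial interaction of finite range, with strength $J$ and classical limit $h$. It turns out that there is an \emph{exact} correspondence. If $\beta J\le cS$, then there is a real, exponentially decaying classical interaction $\Phi$ with
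\[
\|\Phi-\beta h\|\le C\,\frac{\beta J(1+\beta J)}{S},
\]
such that passing to the Husimi measure is an affine homeomorphism
\[
\{\beta\text{-KMS states of the spin }S\text{ system}\}\longrightarrow\{\text{Gibbs measures of }\Phi\}.
\]
Classical phase transitions take place when $\beta J$ is of order one. For large $S$ they lie well inside the range of the theorem, which assumes nothing about the behavior of the classical model.

The classical limit of the free energy is due to Lieb \cite{Lieb} and Simon \cite{Simon}. For states, the closest results known to us are the following. Drago, Pettinari and van de Ven \cite{DPV} proved that limit points of KMS states as $S\to\infty$ are classical KMS states, and they obtained uniqueness at high temperature uniformly in $S$. Biskup, Chayes and Starr \cite{BCS} transferred chessboard estimates from the classical to the quantum model for $\beta\ll\sqrt S$, provided the quantum model is reflection positive. De Roeck, Maes, Neto\v cn\'y and Sch\"utz \cite{DMNS} showed that classical restrictions of quantum Gibbs states are Gibbsian at high temperature. Quantum Pirogov-Sinai theory \cite{BKU,DFF} treats small quantum perturbations of discrete classical models, and anharmonic crystals can be described by Gibbs measures on path space \cite{AKKR}. To our knowledge no classification of the KMS states of general large-spin systems was known outside the high temperature region.

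Our method descends from the proof of uniqueness of KMS states by equations of Kirkwood-Salzburg type, see \cite{Green}, \cite[Prop.~6.2.45]{BR} and \cite{DPV}. It is also related to the ground state expansion of Kirkwood and Thomas \cite{KT}. The new step is to write such an equation relative to a coherent state. It then determines all quantum fluctuations around a given classical configuration, but leaves the distribution of that configuration free. This is why it remains contractive when there are several phases.

Section~\ref{BasSec} fixes the notation. In Section~\ref{LocSec} we derive and solve the equation just described, and in Section~\ref{EffSec} we construct $\Phi$.

Section~\ref{KMSSec} contains the main result, Theorem~\ref{MainThm}, and the computation of the center of the GNS von Neumann algebra.

In Section~\ref{FormalSec} we expand $\Phi$ to all orders in $\lambda$. Wherever the classical Gibbs measure depends smoothly on the interaction, this gives formal KMS functionals for infinitely many degrees of freedom as expansions of true KMS states.

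In Section~\ref{PhaseSec} we prove symmetry breaking for $\beta_0\le\beta\le c_0S$ in a general class of models, which includes the Heisenberg ferromagnet with cubic anisotropy. Appendix~\ref{KMSApp} contains a standard reformulation of the KMS condition.

\section{Basic definitions}
\label{BasSec}

The letters $V,\Lambda,X,Y$ denote finite subsets of $\ZZ^d$. Connectedness refers to nearest neighbors, and limits in $V$ are taken along any increasing sequence exhausting $\ZZ^d$.

The classical phase space is $M=(S^2)^{\ZZ^d}$, and $d\Omega_\Lambda$ is the normalized area measure for the spins in $\Lambda$. We fix an arbitrary decay rate $\kappa\ge0$. A \emph{classical interaction} is a family $\Psi=(\Psi_X)$, indexed by the non-empty connected sets, of continuous functions of $\Omega_X$ with
\[
\|\Psi\|:=\sup_x\sum_{X\ni x}e^{\kappa|X|}\|\Psi_X\|_\infty<\infty .
\]
For real $\Psi$ put
\begin{equation}\label{Kernel}
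W_\Lambda=\sum_{X\cap\Lambda\ne\emptyset}\Psi_X,\qquad
\gamma_\Lambda(f)=\frac{\int f\,e^{-W_\Lambda}\,d\Omega_\Lambda}{\int e^{-W_\Lambda}\,d\Omega_\Lambda}.
\end{equation}
Thus $\gamma_\Lambda(f)$ is a function of the spins outside $\Lambda$. A probability measure $\mu$ on $M$ is a \emph{Gibbs measure} of $\Psi$ if $\mu(\gamma_\Lambda(f))=\mu(f)$ for all $\Lambda$ and $f\in C(M)$, see \cite{Geo}. Equivalently, for each $\Lambda$ the measure $e^{W_\Lambda}\mu$ is invariant under independent rotations of the spins in $\Lambda$.

For $S\in\{\frac12,1,\frac32,\dots\}$ let $U$ be the representation of $SU(2)$ on $\mathbb C^{2S+1}$. Let $s^1,s^2,s^3$ be the spin operators divided by $S$. With $\lambda=1/S$ they satisfy
\begin{equation}\label{Relations}
[s^1,s^2]=\im\lambda s^3\ \text{ and cyclically},\qquad \sum_a(s^a)^2=1+\lambda .
\end{equation}
We place one copy $s_x^a$ at each site. The operators at the sites of $V$ generate a full matrix algebra $\Alg_V$. The union of these algebras is $\Aloc$, and its norm closure is $\Alg$. A \emph{word} is a product of letters $s_x^a$.

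\begin{definition}
A \emph{spin interaction} is a family $I=(I_X)$, indexed by the non-empty connected sets with at most $k$ points. Each $I_X$ is a self-adjoint linear combination of words of length at most $k$ in the $s_x^a$, $x\in X$, with coefficients independent of $S$. We require that its \emph{strength}
\[
J=\sup_x\sum_{X\ni x}\big(\text{sum of the moduli of the coefficients of }I_X\big)
\]
be finite. Its \emph{classical limit} $h=(h_X)$ is obtained by replacing $s_x^a$ by $\Omega_x^a$.
\end{definition}

Translation invariance is not assumed. Until Section~\ref{PhaseSec}, the constants $c,C$ depend only on $d$, $k$ and $\kappa$.

Put $H_V=\sum_{X\subseteq V}I_X$. The limit $\alpha_t(A)=\lim_V e^{\im tH_V}Ae^{-\im tH_V}$ exists and defines the dynamics on $\Alg$ \cite[Thm.~6.2.4]{BR}. By a \emph{KMS state} we mean a KMS state for $\alpha$ at the inverse temperature $\beta>0$.

Let $|0\rangle$ be a unit vector with $s^3|0\rangle=|0\rangle$, and let $G=SU(2)^{\ZZ^d}$. In any finite volume an element $g\in G$ defines the coherent state $|g\rangle=\bigotimes_xU(g_x)|0\rangle$. Up to a phase it depends only on the configuration $\Omega=(g_xe_3)_x\in M$, and we also write $|\Omega\rangle$. Functions on $M$ are regarded as functions on $G$. For a function $f$ of $\Omega_V$ set
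\[
Q(f)=(2S+1)^{|V|}\int f(\Omega)\,|\Omega\rangle\langle\Omega|\,d\Omega_V .
\]
By Schur orthogonality $Q(1)=1$ and $Q(f)$ does not depend on $V$. Hence every state $\omega$ of $\Alg$ defines a probability measure $\mu_\omega$ on $M$ by $\mu_\omega(f)=\omega(Q(f))$. This is the \emph{Husimi measure} of $\omega$.

\section{Locality of the Gibbs operator}
\label{LocSec}

In this section $\beta$ and the coefficients of $I$ may be complex, and $I_X$ need not be self-adjoint. We assume
\begin{equation}\label{Theta}
\theta:=k^23^k\,\frac{|\beta|J}{S}\le\frac18 .
\end{equation}

Let $t^\pm=(s^1\pm\im s^2)/2$, so that $t^+|0\rangle=0$ and $\|t^\pm\|\le1$. The covectors $\langle n|=\langle0|(t^+)^n$, $0\le n\le2S$, form a basis and have norm at most one. They satisfy
\begin{equation}\label{Ladder}
\begin{gathered}
\langle n|t^+=\langle n+1|,\qquad \langle n|s^3=(1-n\lambda)\langle n|,\\
\langle n|t^-=\tfrac14n\lambda\big(2-(n-1)\lambda\big)\langle n-1|,
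\end{gathered}
\end{equation}
where $\langle 2S+1|=0$. All coefficients in (\ref{Ladder}) have modulus at most one.

From now on $n$ denotes a finitely supported function $\ZZ^d\to\{0,\dots,2S\}$. In any volume containing its support we put $\langle g,n|=\bigotimes_x\langle n_x|U(g_x)^*$. For $A\in\Aloc$ define functions $A_{nn'}\in C(G)$ and a norm by
\[
\langle g,n|A=\sum_{n'}A_{nn'}(g)\,\langle g,n'|,\qquad
|A|=\max\Big\{\|A\|,\ \sup_n\sum_{n'}\|A_{nn'}\|_\infty\Big\}.
\]
These do not depend on the volume in which they are computed.

\begin{lemma}\label{NormLem}
\begin{enumerate}
\item One has $|AB|\le|A||B|$ and $|s_x^a|\le3$. In particular $|A|$ is finite for $A\in\Aloc$.
\item For a word $w$, the expectation $\langle\Omega|w|\Omega\rangle$ is given by a polynomial in $\lambda$ and $\Omega$ which is independent of $S$. Its value at $\lambda=0$ is the classical monomial $w(\Omega)$.
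\end{enumerate}
\end{lemma}
\begin{proof}
Products of operators correspond to products of the matrices $(A_{nn'})$. Moreover $U(g_x)^*s^aU(g_x)=v_3s^3+(v_1-\im v_2)t^++(v_1+\im v_2)t^-$, where $v$ is a real unit vector with $v_3=\Omega_x^a$. By (\ref{Ladder}) each row of the matrix of $s_x^a$ has at most three non-zero entries, each bounded by one. This proves the first part.

Next, $\langle\Omega|w|\Omega\rangle=w_{00}(g)$ is a sum, over paths from $0$ to $0$, of products of these entries. The restriction $n_x\le2S$ may be dropped, because the coefficient for the step from $2S+1$ to $2S$ vanishes. We obtain a polynomial in $\lambda$. Its coefficients are polynomials in the rotation matrices which depend only on $\Omega$, hence polynomials in $\Omega$. At $\lambda=0$ there are no downward steps, so only the diagonal entries $\Omega_x^a$ contribute.
\end{proof}

Let $\Ban$ be the Banach algebra obtained by completing $\Aloc$ in the norm $|\cdot|$. The functions $A_{nn'}$ and the inclusion into $\Alg$ extend to $\Ban$ by continuity. We use the same letter for an element of $\Ban$ and its image in $\Alg$. Put
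\[
\rho_V=e^{-\beta H_V},\qquad \sigma_V(A)=\rho_VA\rho_V^{-1}.
\]

\begin{lemma}\label{SigmaLem}
For $A\in\Aloc$ the limit $\sigma(A)=\lim_V\sigma_V(A)$ exists in $\Ban$. Moreover $|s_x^a-\sigma_V(s_x^a)|\le2\theta$ for all $V$.
\end{lemma}
\begin{proof}
Let $\delta_V=[H_V,\,\cdot\,]$. By (\ref{Relations}), $\delta_V$ maps a word of length $p$ to a combination of words of length at most $p+k-1$. The moduli of the coefficients add up to at most $pkJ/S$. For $j\ge1$, therefore, $\delta_V^j(s_x^a)$ is a combination of words of length at most $jk$, with total coefficient at most $j!\,(k^2J/S)^j$. Thus
\begin{equation}\label{DeltaBound}
\frac{|\beta|^j}{j!}\,\big|\delta_V^j(s_x^a)\big|\le\theta^j .
\end{equation}
For fixed $j$ the element $\delta_V^j(s_x^a)$ is independent of $V$ once $V$ is large. Summing the exponential series proves both claims for the letters. Since $\sigma_V$ is multiplicative, convergence follows for every local $A$.
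\end{proof}

We now come to the basic equation. The rotated raising operator is
\[
\tau_x(g)=U(g_x)\,t_x^+\,U(g_x)^*=\sum_au_x^a(g)\,s_x^a,\qquad |u_x^a|\le\tfrac12 .
\]
For each $n\ne0$ choose once and for all a site $x=x(n)$ with $n_x>0$. Let $n^-$ be obtained from $n$ by lowering $n_x$ by one. Then
\begin{equation}\label{Annihilate}
\tau_x(g)|g\rangle=0,\qquad \langle g,n^-|\,\tau_x(g)=\langle g,n| .
\end{equation}
For $n\ne0$ define
\begin{equation}\label{TDef}
T_{nn'}=\sum_au_x^a\cdot\big(s_x^a-\sigma(s_x^a)\big)_{n^-n'}\in C(G),
\end{equation}
and define $T^V_{nn'}$ in the same way with $\sigma_V$. By Lemma~\ref{SigmaLem},
\begin{equation}\label{TBound}
\sum_{n'}\|T^V_{nn'}\|_\infty\le3\theta,\qquad
\lim_V\sum_{n'}\|T^V_{nn'}-T_{nn'}\|_\infty=0
\end{equation}
for each $n\neq0$, and the first bound also holds for $T$. As $3\theta<1$, the contraction principle gives the following lemma.

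\begin{lemma}\label{FixLem}
Let $\mathfrak X$ be $C(G)$ or the Banach space of complex measures on $G$, and let $y_0\in\mathfrak X$. Then the system
\begin{equation}\label{KS}
y_n=\sum_{n'}T_{nn'}\,y_{n'},\qquad n\ne0,
\end{equation}
has exactly one bounded solution in $\mathfrak X$. It satisfies $\|y_n\|\le3\theta\|y_0\|$ for $n\ne0$. The same holds for $T^V$.
\end{lemma}

Let $(r_n)$ and $(r_n^V)$ be the solutions in $C(G)$ with zeroth component $1$. For $A\in\Ban$ put
\[
[A]=\sum_nA_{0n}\,r_n,\qquad [A]_V=\sum_nA_{0n}\,r_n^V .
\]
Both functions are bounded by $|A|$.

\begin{proposition}\label{LocalProp}
The function $Z_V(\Omega)=\langle\Omega|\rho_V|\Omega\rangle$ has no zeros. For $A\in\Aloc$,
\begin{equation}\label{Bracket}
[A]_V=\frac{\langle\Omega|A\rho_V|\Omega\rangle}{Z_V(\Omega)},\qquad
\big|[A]_V-\langle\Omega|A|\Omega\rangle\big|\le3\theta|A| .
\end{equation}
If $A_V\to A$ in $\Ban$, then $[A_V]_V\to[A]$ uniformly. In particular $[A]\in C(M)$.
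\end{proposition}
\begin{proof}
Let $v_n=\langle g,n|\rho_V|g\rangle$. It vanishes unless $n$ is supported in $V$. Not all $v_n$ vanish, since $\rho_V$ is invertible. For $n\ne0$ the identities (\ref{Annihilate}) give
\[
v_n=\langle g,n^-|(\tau_x\rho_V-\rho_V\tau_x)|g\rangle
=\langle g,n^-|\big(\tau_x-\sigma_V(\tau_x)\big)\rho_V|g\rangle
=\sum_{n'}T^V_{nn'}(g)\,v_{n'} .
\]
By (\ref{TBound}) the maximum of $|v_n|$ can only be attained at $n=0$. Hence $Z_V=v_0\ne0$, and $v_n/v_0=r_n^V$ by Lemma~\ref{FixLem}. This yields (\ref{Bracket}).

Let $\epsilon_n=\limsup_V\|r_n^V-r_n\|_\infty$, so that $\epsilon_n\le2$ and $\epsilon_0=0$. Subtracting the two systems and using (\ref{TBound}) and dominated convergence, we get $\epsilon_n\le3\theta\sup_{n'}\epsilon_{n'}$. Thus all $\epsilon_n$ vanish. The last claim follows, again by dominated convergence.
\end{proof}

\section{The effective interaction}
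\label{EffSec}

Let $F_V=-\log Z_V$, with the branch that vanishes at $\beta=0$. Define
\begin{equation}\label{PhiDef}
\Phi_X=\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}F_Y,\qquad\text{so that}\qquad
\langle\Omega|e^{-\beta H_V}|\Omega\rangle=\exp\Big(-\sum_{X\subseteq V}\Phi_X(\Omega)\Big).
\end{equation}
We call $\Phi$ the \emph{effective interaction}. It is real for real $\beta$, and it inherits the lattice symmetries and rotation symmetries of $I$. We still allow complex $\beta$.

\begin{theorem}\label{PhiThm}
There are constants $c,C>0$ such that $|\beta|J\le cS$ implies (\ref{Theta}) and the following. The function $\Phi_X$ vanishes unless $X$ is connected, and
\begin{equation}\label{PhiBound}
\|\Phi-\beta h\|\le C\,\frac{|\beta|J(1+|\beta|J)}{S}.
\end{equation}
\end{theorem}
\begin{proof}
Put $R=1+4e^\kappa(2d)^2$ and $c=(8k^23^kR^k)^{-1}$. Suppose $X$ is the disjoint union of two non-empty sets $X_1,X_2$ which are not adjacent. Then $F_Y=F_{Y\cap X_1}+F_{Y\cap X_2}$ for $Y\subseteq X$, and the alternating sum (\ref{PhiDef}) vanishes.

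Now let $X$ be connected. For $z\in\mathbb C^X$ with $|z_x|\le R$ consider
\[
H(z)=\sum_{Y\subseteq X}\Big(\prod_{y\in Y}z_y\Big)I_Y .
\]
This interaction has strength at most $R^kJ$. So Section~\ref{LocSec} applies to it at each inverse temperature $t\beta$, $0\le t\le1$, with $\theta$ replaced by $R^k\theta\le1/8$. By Proposition~\ref{LocalProp} the function
\[
F(z)=-\log\langle\Omega|e^{-\beta H(z)}|\Omega\rangle
=\beta\int_0^1\frac{\langle\Omega|H(z)e^{-t\beta H(z)}|\Omega\rangle}{\langle\Omega|e^{-t\beta H(z)}|\Omega\rangle}\,dt
\]
is holomorphic in the polydisc. Since $|H(z)|\le3^kR^kJ|X|$, the same proposition shows that $E(z)=F(z)-\beta\langle\Omega|H(z)|\Omega\rangle$ is bounded by $C|X||\beta|^2J^2/S$.

At the indicator function $1_Y$ of a subset $Y\subseteq X$ we have $H(1_Y)=H_Y$. With $I_X=0$ for $|X|>k$ it follows that
\[
\Phi_X-\beta\langle\Omega|I_X|\Omega\rangle
=\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}E(1_Y)
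=\int_{[0,1]^X}\Big(\prod_{x\in X}\frac{\partial}{\partial z_x}\Big)E\;dz .
\]
Cauchy's estimate gives
\begin{equation}\label{Termwise}
\big|\Phi_X-\beta\langle\Omega|I_X|\Omega\rangle\big|\le C\,|X|\,(R-1)^{-|X|}\,\frac{|\beta|^2J^2}{S}.
\end{equation}
At most $(2d)^{2p}$ connected sets with $p$ points contain a given site. So the norm of the interaction on the left of (\ref{Termwise}) is at most $C|\beta|^2J^2S^{-1}\sum_pp\,4^{-p}$. Finally, by Lemma~\ref{NormLem} the interaction $\langle\Omega|I_X|\Omega\rangle-h_X$ has norm at most $CJ/S$.
\end{proof}

\begin{example}
For free spins, $I_{\{x\}}=-s_x^3$, one finds
\[
\Phi_{\{x\}}=-2S\log\Big(\cosh\frac\beta{2S}+\Omega_x^3\sinh\frac\beta{2S}\Big)
=-\beta\Omega_x^3-\frac{\beta^2}{4S}\big(1-(\Omega_x^3)^2\big)+O\Big(\frac{\beta^3}{S^2}\Big).
\]
Hence the term $\beta^2/S$ in (\ref{PhiBound}) cannot be improved.
\end{example}

\section{KMS states and Gibbs measures}
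\label{KMSSec}

From now on $I$ is self-adjoint, $\beta>0$ and $\beta J\le cS$. The symbols $W_\Lambda$ and $\gamma_\Lambda$ refer to $\Phi$. By Lemma~\ref{KMSLem}, a state $\omega$ is a KMS state if and only if
\begin{equation}\label{KMS}
\omega(AB)=\omega\big(B\sigma(A)\big)\qquad\text{for all }A\in\Aloc,\ B\in\Alg .
\end{equation}
By continuity it suffices to check this for local $B$. The first step shows that every KMS state solves the system (\ref{KS}).

\begin{proposition}\label{ReconProp}
Let $\omega$ be a KMS state. Then for $f\in C(M)$ and $A\in\Ban$,
\begin{equation}\label{Recon}
\omega\big(Q(f)A\big)=\mu_\omega\big(f\,[A]\big).
\end{equation}
\end{proposition}
\begin{proof}
For $f\in C(G)$ depending on finitely many sites, and for $V$ large, put
\[
Q_n(f)=(2S+1)^{|V|}\int_{SU(2)^V}f(g)\,|g\rangle\langle g,n|\,dg .
\]
This is independent of $V$, and $Q_0=Q$ on functions of $\Omega$. The Cauchy-Schwarz inequality and Schur orthogonality give $\|Q_n(f)\|\le\|f\|_\infty$, because the covectors $\langle n_x|$ have norm at most one. Hence $Q_n$ extends to $C(G)$, and $\nu_n=\omega\circ Q_n$ is a complex measure of norm at most one. The definition of $A_{nn'}$ gives
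\begin{equation}\label{QA}
Q_n(f)\,A=\sum_{n'}Q_{n'}(fA_{nn'})
\end{equation}
for local $A$, and by continuity for all $A\in\Ban$.

Let $n\ne0$ and $x=x(n)$. The two identities (\ref{Annihilate}) become
\[
\sum_as_x^a\,Q_{n^-}(fu_x^a)=0,\qquad \sum_aQ_{n^-}(fu_x^a)\,s_x^a=Q_n(f).
\]
Apply $\omega$ to both, use (\ref{KMS}) in the first, and subtract. With (\ref{QA}) and (\ref{TDef}) we obtain
\[
\nu_n(f)=\sum_a\omega\Big(Q_{n^-}(fu_x^a)\big(s_x^a-\sigma(s_x^a)\big)\Big)=\sum_{n'}\nu_{n'}(fT_{nn'}).
\]
So $(\nu_n)$ is a bounded solution of (\ref{KS}) in the space of measures. The family $(r_n\nu_0)$ is another one with the same zeroth component. Lemma~\ref{FixLem} implies $\nu_n=r_n\nu_0$. Now (\ref{Recon}) follows from (\ref{QA}) with $n=0$.
\end{proof}

\begin{proposition}\label{ToGibbsProp}
The Husimi measure of a KMS state is a Gibbs measure of $\Phi$.
\end{proposition}
\begin{proof}
Let $\mu=\mu_\omega$ and $g\in SU(2)^\Lambda$, and let $U=\bigotimes_{x\in\Lambda}U(g_x)\in\Aloc$. Then $UQ(f)U^*=Q(f\circ g^{-1})$. By (\ref{KMS}) and (\ref{Recon}),
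\[
\mu(f\circ g^{-1})=\omega\big(Q(f)\,U^*\sigma(U)\big)=\mu\big(f\,[U^*\sigma(U)]\big).
\]
Proposition~\ref{LocalProp}, (\ref{PhiDef}) and Theorem~\ref{PhiThm} identify the last factor:
\[
[U^*\sigma(U)](\Omega)=\lim_V\frac{\langle\Omega|U^*\rho_VU|\Omega\rangle}{Z_V(\Omega)}
=\lim_V\frac{Z_V(g\Omega)}{Z_V(\Omega)}=e^{W_\Lambda(\Omega)-W_\Lambda(g\Omega)} .
\]
For $f=(\varphi e^{W_\Lambda})\circ g$ we get $\mu(\varphi\,e^{W_\Lambda})=\mu((\varphi\circ g)\,e^{W_\Lambda})$. Thus $e^{W_\Lambda}\mu$ is invariant under all rotations of the spins in $\Lambda$.
\end{proof}

For the converse we must show that a classical Gibbs measure produces a \emph{positive} functional. The reason is that a classical boundary condition is a projection onto a coherent state.

\begin{proposition}\label{FromGibbsProp}
Let $\mu$ be a Gibbs measure of $\Phi$. Then $\omega(A)=\mu([A])$, $A\in\Aloc$, extends to a KMS state with Husimi measure $\mu$.
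\end{proposition}
\begin{proof}
Let $\Lambda\subseteq V$. Define $\gamma_\Lambda^V$ as in (\ref{Kernel}), with the weight $Z_V$ in place of $e^{-W_\Lambda}$. By (\ref{PhiDef}) and Theorem~\ref{PhiThm}, $\gamma_\Lambda^V(f_V)\to\gamma_\Lambda(f)$ uniformly whenever $f_V\to f$ uniformly.

Fix the spins outside $\Lambda$, and let $\Pi=1_\Lambda\otimes|\Omega_{V\setminus\Lambda}\rangle\langle\Omega_{V\setminus\Lambda}|$. By (\ref{Bracket}) and $Q(1)=1$,
\begin{equation}\label{Conditioned}
\gamma_\Lambda^V([A]_V)=\frac{\tr(\Pi A\rho_V)}{\tr(\Pi\rho_V)}\qquad\text{for }A\in\Alg_V .
\end{equation}
The projection $\Pi$ commutes with $\Alg_\Lambda$. Hence (\ref{Conditioned}) restricts to a state of $\Alg_\Lambda$. Its value on $Q(f)$, for a function $f$ of $\Omega_\Lambda$, is $\gamma_\Lambda^V(f)$. Moreover, for $A,B\in\Alg_\Lambda$,
\[
\tr(\Pi AB\rho_V)=\tr(\Pi B\rho_VA)=\tr\big(\Pi B\sigma_V(A)\rho_V\big).
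\]

Now let $V$ tend to $\ZZ^d$, using Lemma~\ref{SigmaLem} and Proposition~\ref{LocalProp}. For each boundary condition, $A\mapsto\gamma_\Lambda([A])$ is a state of $\Alg_\Lambda$, and
\[
\gamma_\Lambda([Q(f)])=\gamma_\Lambda(f),\qquad \gamma_\Lambda([AB])=\gamma_\Lambda([B\sigma(A)]).
\]
We integrate these statements with respect to $\mu=\mu\circ\gamma_\Lambda$. It follows that $\omega$ is a state on each $\Alg_\Lambda$, hence extends to a state of $\Alg$, and that $\mu_\omega=\mu$. The formula $\omega(A)=\mu([A])$ persists for $A\in\Ban$ by continuity. So the last identity gives (\ref{KMS}).
\end{proof}

We can now state the main result.

\begin{theorem}\label{MainThm}
Let $I$ be a spin interaction of strength $J$ on $\ZZ^d$, and let $0<\beta J\le cS$. Then $\omega\mapsto\mu_\omega$ is an affine homeomorphism from the set of $\beta$-KMS states onto the set of Gibbs measures of the effective interaction $\Phi$, which satisfies (\ref{PhiBound}). The inverse map is given by
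\[
\omega(A)=\int_M[A]\,d\mu,\qquad A\in\Aloc .
\]
\end{theorem}
\begin{proof}
The map takes values in the Gibbs measures by Proposition~\ref{ToGibbsProp}, and it is onto by Proposition~\ref{FromGibbsProp}. Equation (\ref{Recon}) with $f=1$ shows that it is injective and gives its inverse. Both maps are affine and weak-$*$ continuous.
\end{proof}

In \cite{Wal} representations are distinguished by their commutants. In the present setting the center of the commutant is a classical object.

\begin{corollary}\label{CenterCor}
Let $\omega$ be a KMS state with GNS representation $\pi_\omega$. Then the center of $\pi_\omega(\Alg)''$ is isomorphic to the algebra of tail measurable functions in $L^\infty(M,\mu_\omega)$. In particular $\pi_\omega(\Alg)''$ is a factor if and only if $\mu_\omega$ is an extremal Gibbs measure.
\end{corollary}
\begin{proof}
The positive KMS functionals dominated by a multiple of $\omega$ correspond to the positive elements of the center \cite[Prop.~5.3.29]{BR}. The non-normalized Gibbs measures dominated by a multiple of $\mu_\omega$ correspond to the bounded non-negative tail measurable densities \cite[Thm.~7.7]{Geo}. On either side, domination means that the difference belongs to the cone again. So Theorem~\ref{MainThm} yields a unital order isomorphism between two commutative $C^*$-algebras, and such a map is a $*$-isomorphism. Extremality of a Gibbs measure is equivalent to triviality of its tail algebra.
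\end{proof}

\begin{remark}
\begin{enumerate}
\item The correspondence respects the symmetries of $I$. If $f$ and $f'$ depend on disjoint sets of sites, then $\omega(Q(f)Q(f'))=\mu_\omega(ff')$. Thus long range order and the decay of correlations are the same on both sides.
\item For a coupling $\mathcal J$ between the usual, unnormalized spin operators, the hypothesis reads $T\ge C\mathcal JS$. Ordering temperatures are of order $\mathcal JS^2$.
\end{enumerate}
\end{remark}

\section{Formal KMS functionals}
\label{FormalSec}

We now fix $\beta$ and let $S$ tend to infinity.

\begin{proposition}\label{ExpProp}
There are interactions $\Phi^{(0)}=\beta h,\ \Phi^{(1)},\ \Phi^{(2)},\dots$ of finite range, with polynomial terms, such that for every $p$
\[
\Big\|\Phi-\sum_{j<p}S^{-j}\Phi^{(j)}\Big\|=O(S^{-p}).
\]
For every word $w$ the function $[w]$ has an asymptotic expansion in powers of $1/S$, uniformly on $M$. Its coefficients are polynomials in finitely many spins.
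\end{proposition}
\begin{proof}
Each $\Phi_X$ is holomorphic in $\beta$ on the disc $|\beta|J\le cS$. Write $\Phi=\sum_{j\ge1}\beta^j\phi_j$. Cauchy's estimate and (\ref{Termwise}) give $\|\phi_j\|\le CS(J/cS)^j$. Thus the terms with $j>p$ contribute $O(S^{-p})$.

The coefficient $\phi_{j,X}$ is homogeneous of degree $j$ in the $I_Y$. The alternating sum (\ref{PhiDef}) retains only those monomials whose sets $Y$ cover $X$. Hence $\phi_{j,X}=0$ for $|X|>jk$. By Lemma~\ref{NormLem}, $\phi_j$ is therefore a polynomial in $\lambda$ whose coefficients are polynomial interactions of finite range. The bound on $\|\phi_j\|$ shows that it is divisible by $\lambda^{j-1}$. This proves the first claim.

The functions $[w]_V$ are holomorphic on the same disc and bounded by $|w|$. So their $j$-th Taylor coefficients are bounded by $|w|(J/cS)^j$, and they are polynomials in $\lambda$ and $\Omega$. The kernel $T^V$ vanishes at $\beta=0$, and each Taylor coefficient of one of its rows has finitely many entries and is eventually independent of $V$. By induction on $j$ in (\ref{KS}), the $j$-th Taylor coefficient of $[w]_V$ is independent of $V$ for large $V$. We conclude as before.
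\end{proof}

Let $\mathcal A$ be the $\lambda$-adically complete $*$-algebra over $\mathbb C[[\lambda]]$ generated by self-adjoint elements $s_x^a$, subject to (\ref{Relations}) at each site and commuting at different sites. It is the usual deformation quantization of the local polynomial functions on $M$. The total Hamiltonian is not an element of $\mathcal A$. However, $\delta=\sum_X[I_X,\,\cdot\,]$ is a derivation of order $\lambda$, so that $e^{-\beta\delta}$ is an automorphism. As in \cite{BFLS,BRW}, a \emph{formal KMS functional} is a $\mathbb C[[\lambda]]$-linear functional $\omega_\lambda$ with
\[
\omega_\lambda(AB)=\omega_\lambda\big(B\,e^{-\beta\delta}A\big).
\]
It is called positive if each $\omega_\lambda(A^*A)$ is zero or has a positive leading coefficient. On its GNS space $e^{-\beta\delta}$ plays the role of the modular operator of \cite{Wal}.

\begin{corollary}\label{FormalCor}
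Consider a closed space of real interactions which contains $\Phi$ for all large $S$. Suppose that, for $\Psi$ near $\beta h$ in this space, Gibbs measures $\mu_\Psi$ can be chosen so that $\Psi\mapsto\mu_\Psi(f)$ is smooth for every local polynomial $f$. Let $\omega_S$ be the KMS state corresponding to $\mu_\Phi$. Then $\omega_S(w)$ has an asymptotic expansion in $1/S$ for every word $w$. These expansions define a positive formal KMS functional with classical limit $\mu_{\beta h}$.
\end{corollary}
\begin{proof}
We have $\omega_S(w)=\mu_\Phi([w])$. Proposition~\ref{ExpProp} and Taylor's formula give the expansion, with leading term $\mu_{\beta h}(w(\Omega))$. The relations (\ref{Relations}) and positivity hold for each $S$, hence for the asymptotic series. By (\ref{DeltaBound}), $\sigma(w)$ agrees with the expansion of $e^{-\beta\delta}w$ up to any order, in operator norm. So (\ref{KMS}) passes to the series too.
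\end{proof}

The hypothesis concerns the classical model only. For translation invariant interactions it holds at high temperature \cite{Isr}. One should not expect it at a critical point, whereas Theorem~\ref{MainThm} remains valid there.

\section{Phase transitions}
\label{PhaseSec}

By Theorem~\ref{MainThm}, any feature of the classical phase diagram that is stable under small symmetric perturbations is present for large spin. We carry this out for the breaking of discrete symmetries.

Let $d\ge2$ and $r\ge1$, and put $B_x=x+\{0,\dots,r\}^d$. Suppose that $I$ consists of the translates of one term $I_{B_0}$. We assume the following.
\begin{itemize}
\item A finite group $K\subset SO(3)$, rotating all spins simultaneously, leaves $I_{B_0}$ invariant.
\item The minima of $h_{B_0}$ are exactly the constant configurations with value in one orbit $\Sigma\subset S^2$ of $K$, and the Hessian is positive definite there.
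\end{itemize}

\begin{theorem}\label{PhaseThm}
For every $\epsilon>0$ there are $\beta_0,c_0>0$ such that the following holds whenever $\beta_0\le\beta\le c_0S$. For each $m\in\Sigma$ there is a KMS state $\omega_m$ with $|\omega_m(s_x)-m|\le\epsilon$ for all $x$. There are at least $|\Sigma|$ extremal KMS states.
\end{theorem}
\begin{proof}
We apply a Peierls argument to $\Phi$. In this proof distance, adjacency and connectedness refer to the maximum norm on $\ZZ^d$. We use the following fact \cite[App.~B.15]{FV}. If a finite set and its complement are both connected, then the points of either one which are adjacent to the other form a connected set.

\emph{Contours.} Adding a constant, we may assume $\min h_{B_0}=0$. Put
\[
e_x=h_{B_x}(\Omega),\qquad \varrho_x=\min_{m\in\Sigma}\max_{y\in B_x}|\Omega_y-m| .
\]
By assumption $c_1\varrho_x^2\le e_x\le c_2\varrho_x^2$ with constants $c_2\ge c_1>0$. Fix $0<\eta<\epsilon/3$, smaller than half the distance between any two points of $\Sigma$. Call $x$ \emph{good} if $\varrho_x<\eta$, and \emph{bad} otherwise. The \emph{label} of a good site is the point of $\Sigma$ attaining the minimum. Adjacent good sites have the same label. Choose an integer $L\ge2r$ with
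\begin{equation}\label{LChoice}
\Big(1+\frac{c_1}{2c_2}\Big)^{\lfloor L/2r\rfloor}>\frac{4c_2(4L+1)^d}{c_1\eta^2}.
\end{equation}
A \emph{contour} is a maximal set of bad sites linked by steps of length at most $2L$. Fix $m\in\Sigma$ and a cube $\Lambda$, and consider the measure $\gamma_\Lambda$ with all spins outside $\Lambda$ equal to $m$.

Let $P$ be a contour. Put $N_j=\{x:\dist(x,P)\le j\}$ and $E_j=\sum_{x\in N_j}e_x$. All sites of $N_{2L}\setminus P$ are good, and
\[
c_1\eta^2|P|\le E_j\le4c_2(4L+1)^d|P|\qquad\text{for }0\le j\le2L .
\]
By (\ref{LChoice}) there is a $j$ with $L+r\le j\le2L-r$ and
\begin{equation}\label{Layer}
E_{j+r}-E_{j-r}\le\frac{c_1}{2c_2}\,E_{j-r}.
\end{equation}
The set $N=N_j$ is connected. For each component $O$ of its complement, the sites of $O$ adjacent to $N$ are good and form a connected set. So they have a common label $m_O$. Let $m'$ be the label of the unbounded component.

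Every site outside $\Lambda$ is the starting point of a coordinate ray leading away from $\Lambda$. Once such a ray is outside $N$ it stays outside, because $P$ lies within distance $r\le j$ of $\Lambda$. Consequently all bounded components $O$ lie in $\Lambda$. Also, if $N\not\subseteq\Lambda$, then $m'=m$.

\emph{Removing a contour.} Rotate the spins in each bounded component $O$ by an element $g_O\in K$ with $g_Om_O=m'$. Replace the spins in $N\cap\Lambda$ by arbitrary values within a small distance $\xi$ of $m'$. This preserves the boundary condition. The new energies $e_x'$ are estimated in three cases.
\begin{itemize}
\item If $B_x$ does not meet $N$, in particular if $x\notin N_{j+r}$, then $e_x'=e_x$.
\item If $x\in N_{j-r}$, then $B_x\subseteq N$ and $e_x'\le c_2\xi^2$.
\item Otherwise $x\in N_{j+r}\setminus N_{j-r}$ is good and $B_x$ meets $N$. Each component $O$ meeting $B_x$ contains a site of $B_x$ adjacent to $N$, so $m_O$ is the label of $x$. Hence $\varrho_x'\le\max(\varrho_x,\xi)$ and $e_x'\le(c_2/c_1)e_x+c_2\xi^2$.
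\end{itemize}
With (\ref{Layer}) we obtain, for a fixed $\xi$ independent of $\beta$, $S$ and $P$,
\[
\sum_x(e_x'-e_x)\le-\tfrac12E_{j-r}+c_2\xi^2(4L+1)^d|P|\le-\tfrac14c_1\eta^2|P| .
\]
The interaction $\Psi=\Phi-\beta h$ is invariant under $K$ and is supported on connected sets. So only its terms meeting $N$ change, and their sum changes by at most $2\|\Psi\||N|$.

Let $v$ be the normalized area of a cap of radius $\xi$. For given $P$ there are at most $L|\Sigma||K|^{3^d|N_{2L}|}$ choices of the data $j,m',(g_O)$. For each choice the rotations preserve the area measure. Integrating over the new spins, we see that $P$ is a contour with these data with probability at most
\[
v^{-|N|}\exp\big(-\tfrac14c_1\eta^2\beta|P|+2\|\Psi\||N|\big).
\]
Here $|N|\le|N_{2L}|\le(4L+1)^d|P|$. For $1\le\beta\le c_0S$, (\ref{PhiBound}) gives $\|\Psi\|\le CJ(1+J)c_0\beta$. Thus for small $c_0$ and large $\beta_0$,
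\begin{equation}\label{Peierls}
\mathrm{Prob}(P\text{ is a contour})\le e^{-c_1\eta^2\beta|P|/8}.
\end{equation}

\emph{Conclusion.} Suppose that $x$ is good with a label different from $m$. Then its component of good sites lies in $\Lambda$. After filling the holes of this component, its outer boundary is a connected set of bad sites. This set meets both halves of a coordinate line through $x$. Hence some contour $P$ has a point within distance $2L|P|$ of $x$. The same is trivially true if $x$ is bad. There are at most $(4Lp+1)^d(4L+1)^{2dp}$ such sets $P$ with $p$ points. By (\ref{Peierls}), the probability that $|\Omega_x-m|\ge\eta$ is therefore at most $\min(\epsilon/6,1/3)$ for large $\beta_0$, uniformly in $x$ and $\Lambda$.

A weak limit point as $\Lambda$ increases to $\ZZ^d$ is a Gibbs measure $\mu_m$ of $\Phi$. Let $\omega_m$ be the corresponding KMS state. We have $|\mu_m(\Omega_x)-m|\le2\epsilon/3$, and $|[s_x^a]-\Omega_x^a|\le9\theta$ by (\ref{Bracket}). This proves the first claim for small $c_0$. The events $|\Omega_0-m|\le\eta$ are disjoint, and $\mu_m$ gives the $m$-th of them probability at least $2/3$. So the $\mu_m$ are linearly independent, and the second claim follows from the Krein-Milman theorem.
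\end{proof}

\begin{example}
Consider the Heisenberg ferromagnet with cubic anisotropy,
\[
H=-\sum_{\langle x,y\rangle}s_x\cdot s_y-q\sum_x\sum_a(s_x^a)^4,\qquad q\ne0 .
\]
Distribute the terms evenly over the unit cubes, and let $K$ be the rotation group of the cube. For $q>0$ the orbit $\Sigma$ consists of the six coordinate directions. For $q<0$ it consists of the eight diagonal directions. In every dimension $d\ge2$, and for $\beta_0\le\beta\le c_0S$, there are thus at least six, respectively eight, pure phases. The quantum ferromagnetic exchange is not reflection positive \cite{Speer}, so the method of \cite{BCS} does not apply to it.
\end{example}

We do not prove the breaking of continuous symmetries. For the isotropic ferromagnet with large spin, Theorem~\ref{MainThm} reduces that problem to a classical one: the stability of long range order in the classical Heisenberg model under arbitrarily small, rotation invariant, exponentially decaying perturbations.

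\appendix

\section{The KMS condition for local observables}
\label{KMSApp}

A state $\omega$ is a $\beta$-KMS state if for all $A,B\in\Alg$ there is a bounded continuous function $F$ on the strip $0\le\operatorname{Im}z\le\beta$, holomorphic in its interior, with
\[
F(t)=\omega(B\alpha_t(A)),\qquad F(t+\im\beta)=\omega(\alpha_t(A)B)
\]
for real $t$ \cite[Prop.~5.3.7]{BR}. By the Phragm\'en-Lindel\"of principle it suffices to verify this for $A$ in a dense subset.

\begin{lemma}\label{KMSLem}
Let $I$ be self-adjoint and $\beta>0$, and assume (\ref{Theta}). Then $\omega$ is a $\beta$-KMS state if and only if (\ref{KMS}) holds.
\end{lemma}
\begin{proof}
Let $\delta=\lim_V\delta_V$, which maps $\Aloc$ to itself. By (\ref{DeltaBound}) the series $\sum_j(\im z)^j\delta^j(s_x^a)/j!$ converges for $|z|\le2\beta$, and it represents $\alpha_z(s_x^a)$ for real $z$. We apply $\alpha_t$ and take products. For every local $A$ this extends $t\mapsto\alpha_t(A)$ holomorphically to $|\operatorname{Im}z|<2\beta$. The extension is bounded for $0\le\operatorname{Im}z\le\beta$, and it satisfies $\alpha_{\im\beta}(A)=\sigma(A)$ and $\partial_z\alpha_z(A)=\im\alpha_z(\delta A)$.

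If $\omega$ is a KMS state, then $F(z)=\omega(B\alpha_z(A))$ by uniqueness of analytic continuation, and $z=\im\beta$ gives (\ref{KMS}).

Conversely, apply (\ref{KMS}) to the local elements $\delta^jA$. It shows that the real analytic functions $\omega(\alpha_t(A)B)$ and $\omega(B\alpha_{t+\im\beta}(A))$ have the same Taylor series at $t=0$. So they coincide on $\mathbb R$, and $F(z)=\omega(B\alpha_z(A))$ has the required properties.
\end{proof}

\end{document}
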